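\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\let\cal=\mathcal
\newcommand{\E}{\mathbb E}
\newcommand{\co}{{\rm co}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{con}[theo]{Conjecture}

\begin{document}
\title{The Erd\H{o}s Matching Conjecture for Matching Number Two and Its $\ell_2$-Norm Version}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H{o}s Matching Conjecture of 1965 predicts the maximum size of a family $\cal F\subseteq\binom{[n]}k$ with no $s+1$ pairwise disjoint members. The case $s=1$ is the Erd\H{o}s--Ko--Rado Theorem. We prove the next case, $s=2$, for all $n$ and $k$.

Let $n\ge 3k+1$. If $\cal F\subseteq\binom{[n]}k$ has no three pairwise disjoint members, then
\[|\cal F|\le\binom nk-\binom{n-2}k,\]
with equality if and only if $\cal F$ consists of all $k$-sets meeting a fixed pair.

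We also show that, in the same range, this family is the unique maximizer of the codegree squared sum, of the $\ell_p$-norm of the codegree vector for every real $p\ge2$, and of the number of tight paths of length $2$.
\end{abstract}

\section{Introduction}

A matching is among the simplest hypergraphs that one can forbid, and finding its Tur\'an number is one of the oldest problems of extremal set theory. The Erd\H{o}s--Ko--Rado Theorem solves it for a matching with two edges. This paper solves it for a matching with three edges.

Write $[n]=\{1,\dots,n\}$. The \emph{matching number} $\nu(\cal F)$ of a family $\cal F\subseteq\binom{[n]}k$ is the largest number of pairwise disjoint members of $\cal F$.

\begin{theo}[Erd\H{o}s--Ko--Rado \cite{EKR}; see \cite{HM} for the equality case]\label{EKR}
Let $n\ge2k$. If $\cal F\subseteq\binom{[n]}k$ and $\nu(\cal F)\le1$, then $|\cal F|\le\binom{n-1}{k-1}$. For $n>2k$, equality holds only if $\cal F$ consists of all $k$-sets containing a fixed element.
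\end{theo}

There are two natural families with matching number $s$: all $k$-subsets of a set of size $k(s+1)-1$, and all $k$-sets meeting a set of size $s$. Erd\H{o}s conjectured that one of them is always largest.

\begin{con}[Erd\H{o}s, \cite{Erd}]\label{EMC}
Let $n\ge k(s+1)$. If $\cal F\subseteq\binom{[n]}k$ and $\nu(\cal F)\le s$, then
\[|\cal F|\le\max\left\{\binom{k(s+1)-1}k,\ \binom nk-\binom{n-s}k\right\}.\]
\end{con}

The conjecture was proved for $k=2$ by Erd\H{o}s and Gallai \cite{EG}, for $k=3$ by Frankl \cite{Fra2017}, and for $n=k(s+1)$ by Kleitman \cite{Kle}. For arbitrary $k$ and $s$ there is the following result.

\begin{theo}[Frankl, \cite{Fra2013}]\label{Fra}
Conjecture \ref{EMC} holds for $n\ge(2s+1)k-s$.
\end{theo}

Subsequent progress has mostly concerned large $s$. Frankl and Kupavskii \cite{FK} reached $n\ge(5k-2)s/3$ for sufficiently large $s$. For fixed $k$ and $s\ge s_0(k)$, Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)s$, and Chi, Sun and Wang \cite{CSW} then covered all $n$. (A proof of the whole conjecture is claimed in \cite{Mis}. The later paper \cite{CSW} treats the conjecture as open, and we use nothing from \cite{Mis}.)

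The results for large $s$ do not apply to $s=2$, where Theorem \ref{Fra} and Kleitman's theorem leave the range $3k+1\le n\le5k-3$. To our knowledge, the case $s=2$ has remained open. Our main result settles it. Let
\[\cal C(n,k)=\left\{F\in\binom{[n]}k: F\cap\{1,2\}\ne\emptyset\right\}.\]

\begin{theo}\label{main1}
Conjecture \ref{EMC} holds for $s=2$ and all $n$ and $k$. More precisely, let $n\ge3k+1$. If $\cal F\subseteq\binom{[n]}k$ and $\nu(\cal F)\le2$, then
\[|\cal F|\le\binom nk-\binom{n-2}k,\]
with equality if and only if $\cal F\cong\cal C(n,k)$.
\end{theo}

The \emph{codegree} $d(E)=d_{\cal F}(E)$ of a $(k-1)$-set $E$ is the number of members of $\cal F$ containing $E$. For real $p\ge1$, put
\[\co_p(\cal F)=\sum_{E\in\binom{[n]}{k-1}}d(E)^p.\]
Thus $\co_1(\cal F)=k|\cal F|$. Balogh, Clemen and Lidick\'y \cite{BCL} proposed to study Tur\'an problems with $\co_2$ in place of the number of edges. Brooks and Linz \cite{BL} proved the resulting version of Theorem \ref{EKR}. Wu and Zhang \cite{WZ} extended it to $t$-intersecting families for $n\ge(t+1)(k-t+1)$, and Cao, Lu and Zhang \cite{CLZ2} treated all real $p\ge2$. For families with bounded matching number, the maximum is known when $n$ is sufficiently large in terms of the other parameters \cite{BL,ZCL,ZY}. For $s=2$ we remove this restriction.

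\begin{theo}\label{main2}
Let $\cal F\subseteq\binom{[n]}k$ and $\nu(\cal F)\le2$. If $n\ge3k+1$ and $p\ge2$, then
\[\co_p(\cal F)\le\left(\binom n{k-1}-\binom{n-2}{k-1}\right)(n-k+1)^p+\binom{n-2}{k-1}2^p,\]
with equality if and only if $\cal F\cong\cal C(n,k)$. If $n=3k$, then $\co_2(\cal F)\le2k^2\binom{3k-1}k$, and $\binom{[3k-1]}k$ attains this bound.
\end{theo}

Following \cite{WZ}, let $\zeta_{k-1}(\cal F)$ be the number of tight paths of length $2$ in $\cal F$, that is, of unordered pairs of members sharing exactly $k-1$ elements. We obtain the following generalized Tur\'an result.

\begin{theo}\label{main3}
Let $n\ge3k+1$. If $\cal F\subseteq\binom{[n]}k$ and $\nu(\cal F)\le2$, then
\[\zeta_{k-1}(\cal F)\le\zeta_{k-1}(\cal C(n,k)),\]
with equality if and only if $\cal F\cong\cal C(n,k)$.
\end{theo}

Shifting reduces the range $n\ge 3k+1$ to the single value $n=3k+1$. There we split $[n]$ at random into three $k$-sets $A,B,C$ and one spare element. The main object is the conditional probability, given $A$, that both $B$ and $C$ lie in $\cal F$. This function vanishes on $\cal F$. We prove two inequalities for its components in the eigenspaces of the Johnson graph, and combine them into a sum of squares.

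The joint use of Johnson and Kneser eigenvalues resembles the proof of the Manickam--Mikl\'os--Singhi conjecture by Iarovikova, Kupavskii and Tian \cite{IKT}. Playing a Laplacian inequality against information on the first eigenspace is an idea used by Lata{\l}a and Oleszkiewicz \cite{LO}. Both of those arguments concern convex functions of a sum of weights. A family with no three disjoint members need not be described by weights, and the conditional probability above serves as a substitute.

Sections 2 and 3 develop the two tools, shifting and random partitions. Theorem \ref{main1} is proved in Section 4, and Theorems \ref{main2} and \ref{main3} in Section 5.

\section{The left-compression operation}

For $1\le x<y\le n$ and $F\in\cal F\subseteq\binom{[n]}k$, let
\[\delta_{xy}(F)=\begin{cases}(F\setminus\{y\})\cup\{x\},&\text{if $y\in F$, $x\notin F$ and $(F\setminus\{y\})\cup\{x\}\notin\cal F$;}\\ F,&\text{otherwise,}\end{cases}\]
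and let $\Delta_{xy}(\cal F)=\{\delta_{xy}(F):F\in\cal F\}$. A family fixed by every $\Delta_{xy}$ is \emph{left-compressed}. Replacing an element of a member of such a family by a smaller element outside that member gives another member.

\begin{lemma}[see \cite{Fra1987}]\label{shift}
We have $|\Delta_{xy}(\cal F)|=|\cal F|$ and $\nu(\Delta_{xy}(\cal F))\le\nu(\cal F)$. Every family can be made left-compressed by finitely many operations $\Delta_{xy}$.
\end{lemma}

The other lemmas of this section are also of a standard kind, and we include their short proofs. For a function $h:[0,\infty)\to\mathbb R$, write
\[N_h(\cal F)=\sum_{E\in\binom{[n]}{k-1}}h(d(E)).\]

\begin{lemma}\label{convex}
If $h$ is convex, then $N_h(\Delta_{xy}(\cal F))\ge N_h(\cal F)$.
\end{lemma}

\begin{proof}
A $(k-1)$-set containing both or neither of $x,y$ keeps its codegree. The other $(k-1)$-sets form pairs $E\cup\{x\}$, $E\cup\{y\}$. In each pair the sum of the two codegrees is preserved, and the new codegree of $E\cup\{x\}$ is at least each of the two old ones. By convexity, the contribution of the pair does not decrease.
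\end{proof}

Put $\cal F(\bar n)=\{F\in\cal F:n\notin F\}$ and $\cal F(n)=\{F\setminus\{n\}:n\in F\in\cal F\}$. We regard both as families on $[n-1]$.

\begin{lemma}\label{link}
Let $k\ge2$ and $n\ge3k$. If $\cal F\subseteq\binom{[n]}k$ is left-compressed and $\nu(\cal F)\le2$, then $\cal F(\bar n)$ and $\cal F(n)$ are left-compressed and have matching number at most $2$. Moreover,
\begin{equation}\label{rec}
N_h(\cal F)=N_h(\cal F(\bar n))+N_h(\cal F(n))+\big(h(n-k+1)-h(n-k)\big)|\cal F(n)|.
\end{equation}
\end{lemma}

\begin{proof}
Both families are clearly left-compressed, and $\nu(\cal F(\bar n))\le2$. Suppose that $E_1,E_2,E_3\in\cal F(n)$ are pairwise disjoint. Choose distinct $x_1,x_2,x_3\in[n]$ outside their union. The sets $E_j\cup\{x_j\}$ are pairwise disjoint and belong to $\cal F$, a contradiction.

The $(k-1)$-sets containing $n$ contribute $N_h(\cal F(n))$ to $N_h(\cal F)$. A $(k-1)$-set $E\subseteq[n-1]$ has the same codegree in $\cal F$ and in $\cal F(\bar n)$ unless $E\in\cal F(n)$. In that case every $k$-set containing $E$ lies in $\cal F$, so the two codegrees are $n-k+1$ and $n-k$. This gives (\ref{rec}).
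\end{proof}

\begin{lemma}\label{reverse}
Let $n\ge3k+1$ and $\nu(\cal F)\le2$. If $\Delta_{xy}(\cal F)\cong\cal C(n,k)$, then $\cal F\cong\cal C(n,k)$.
\end{lemma}

\begin{proof}
Let $\Delta_{xy}(\cal F)$ consist of the $k$-sets meeting a pair $S$. The operation $\Delta_{xy}$ does not affect sets containing both or neither of $x,y$. For each $(k-1)$-set $E$ avoiding $x$ and $y$, it preserves the number of members among $E\cup\{x\}$ and $E\cup\{y\}$. If $|S\cap\{x,y\}|\ne1$, this number is always $0$ or $2$, so $\cal F=\Delta_{xy}(\cal F)$.

Otherwise let $S\setminus\{x,y\}=\{z\}$. The same observations show that $\cal F$ contains every $k$-set through $z$. Hence the members avoiding $z$ pairwise intersect. There are $\binom{n-2}{k-1}$ of them, on a ground set of size $n-1>2k$. By Theorem \ref{EKR} they are all the $k$-subsets of $[n]\setminus\{z\}$ through some element, and so $\cal F\cong\cal C(n,k)$.
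\end{proof}

\section{The random partition}

For $1\le j\le n/2$, give the real functions on $\binom{[n]}j$ the inner product $\ip uv=\E[uv]$, where the expectation is over a uniformly random $j$-set. Let $\tau_{xy}$ be the transposition of $x$ and $y$. The Laplacian of the Johnson graph is
\[(Lu)(F)=\sum_{x<y}\big(u(F)-u(\tau_{xy}F)\big).\]
It satisfies
\begin{equation}\label{dirichlet}
\ip u{Lv}=\frac12\sum_{x<y}\E\Big[\big(u(F)-u(\tau_{xy}F)\big)\big(v(F)-v(\tau_{xy}F)\big)\Big].
\end{equation}
For a function $u$ on $\binom{[n]}k$, let $(Tu)(F)$ be the average of $u$ over the $k$-sets disjoint from $F$. Let $\chi_x$ be the indicator function of the sets containing $x$.

\begin{lemma}[see {\cite[Chapter 6]{GM}}]\label{johnson}
The eigenvalues of $L$ on $\binom{[n]}j$ are $i(n+1-i)$ for $0\le i\le j$. Denote the corresponding eigenspaces by $V_i$. Then $V_0$ consists of the constants, and $V_1$ consists of the functions $\sum_xp_x\chi_x$ with $\sum_xp_x=0$. For $j=k$, the operator $T$ acts on $V_i$ as multiplication by
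\[t_i=(-1)^i\prod_{l=0}^{i-1}\frac{k-l}{n-k-l}.\]
\end{lemma}

We write $u_i$ for the orthogonal projection of $u$ onto $V_i$. A linear map from functions on $j$-sets to functions on $j'$-sets that commutes with all permutations of $[n]$ also commutes with $L$. It therefore maps $V_i$ into $V_i$, and it annihilates $V_i$ if $i>j'$.

For a function $u$ on $\binom{[n]}k$, define
\[\partial_{xy}u=\E\big[u(E\cup\{y\})-u(E\cup\{x\})\big],\]
where $E$ is a uniformly random $(k-1)$-subset of $[n]\setminus\{x,y\}$. This number is a constant multiple of $\ip u{\chi_y-\chi_x}$, so it depends only on $u_1$. If $u_1=\sum_xp_x\chi_x$ with $\sum_xp_x=0$, then $\partial_{xy}u=p_y-p_x$ and $\|u_1\|^2=\frac{k(n-k)}{n(n-1)}\sum_xp_x^2$. By polarization,
\begin{equation}\label{levelone}
\ip{u_1}{v_1}=\frac{k(n-k)}{n^2(n-1)}\sum_{x<y}\partial_{xy}u\cdot\partial_{xy}v.
\end{equation}

For the rest of this section, let
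\[k\ge2,\qquad n=3k+1,\qquad m=2k+1,\qquad r=\frac km.\]
Then $t_1=-r$, $t_2=\frac{k-1}{2m}$, and $|t_i|\le t_2$ for $i\ge2$. Fix $\cal F\subseteq\binom{[n]}k$ with $\nu(\cal F)\le2$. Let $f$ be its indicator function, and put $g=1-f$.

Choose a uniformly random ordered partition $[n]=A\cup B\cup C\cup\{z\}$ with $|A|=|B|=|C|=k$. Define two functions on $\binom{[n]}k$ by
\[\psi(A)=\E[f(B)f(C)\mid A],\qquad\varphi(A)=\E[g(B)g(C)\mid A],\]
and set $\alpha=\E f$ and $a=\E\psi$. Expanding $f(B)f(C)=(1-g(B))(1-g(C))$ gives
\begin{equation}\label{phipsi}
\varphi=\psi+2Tg-1.
\end{equation}
In particular, $\E\varphi=1-2\alpha+a$, and $\varphi_i=\psi_i+2t_ig_i$ for $i\ge1$.

\begin{lemma}\label{identities}
We have $\ip g\varphi=1-3\alpha+3a$ and $\alpha-\frac13\le a\le\frac13$. Moreover,
\[\sum_{i=1}^k\|g_i\|^2=\alpha(1-\alpha),\qquad\sum_{i=1}^kt_i\|g_i\|^2=a-\alpha^2,\qquad\sum_{i=1}^k\ip{\psi_i}{g_i}=a\alpha.\]
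\end{lemma}

\begin{proof}
Since $f(A)f(B)f(C)=0$, we have
\[0\le\ip g\varphi=\E[g(A)g(B)g(C)]=1-3\alpha+3a.\]
For the same reason, the three events that two prescribed sets among $A,B,C$ lie in $\cal F$ are disjoint, so $3a\le1$. The three identities follow by removing the constant components from $\ip ff=\alpha$, $\ip f{Tf}=a$ and $\ip\psi f=0$, since $g_i=-f_i$ for $i\ge1$.
\end{proof}

The next two lemmas are the core of the proof. The first controls $\psi$ on $V_1$, and it is here that the spare element is needed.

\begin{lemma}\label{first}
If $\cal F$ is left-compressed, then $\ip{\psi_1}{g_1}\le r\|g_1\|^2$. Equality holds only if $\psi_1=rg_1$.
\end{lemma}

\begin{proof}
Fix $x<y$. For a $(k-1)$-set $E\subseteq[n]\setminus\{x,y\}$, put
\[D(E)=f(E\cup\{x\})-f(E\cup\{y\}).\]
As $\cal F$ is left-compressed, $D(E)\in\{0,1\}$, and so $\partial_{xy}g=\E D\ge0$. Applying $\tau_{xy}$ to the partition, we get
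\[\psi(E\cup\{y\})-\psi(E\cup\{x\})=\E\big[f(B)f(C)-f(\tau_{xy}B)f(\tau_{xy}C)\ \big|\ A=E\cup\{y\}\big].\]
The difference inside the expectation is $0$ if $z=x$. It equals $D(B\setminus\{x\})f(C)$ if $x\in B$, and the case $x\in C$ is symmetric. Each of the last two cases has probability $r$. Averaging over $E$ gives
\begin{equation}\label{swap}
\partial_{xy}\psi=2r\,\E[D(E')f(C')],
\end{equation}
where $(E',C')$ is a uniformly random pair of disjoint subsets of $[n]\setminus\{x,y\}$ of sizes $k-1$ and $k$.

Given $E'$, the set $C'$ is a uniformly random $k$-subset of $U=[n]\setminus(E'\cup\{x,y\})$, and $|U|=2k$. If $D(E')=1$, then $E'\cup\{x\}\in\cal F$, so $C'$ and $U\setminus C'$ cannot both lie in $\cal F$. Hence $\E[f(C')\mid E']\le\frac12$ in this case, and (\ref{swap}) yields
\[\partial_{xy}\psi\le r\,\partial_{xy}g.\]
Multiply by $\partial_{xy}g\ge0$, sum over $x<y$ and apply (\ref{levelone}). This proves the inequality.

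If equality holds, then $\partial_{xy}\psi=r\,\partial_{xy}g$ whenever $\partial_{xy}g>0$. When $\partial_{xy}g=0$, the function $D$ vanishes, so $\partial_{xy}\psi=0$ by (\ref{swap}). Thus $\partial_{xy}(\psi-rg)=0$ for all $x<y$, and $\psi_1=rg_1$ by (\ref{levelone}).
\end{proof}

The second lemma controls the remaining components. For $0\le i\le k$, let
\[w_i=\frac{(k-1)(2k-1)}{3k-1}\cdot\frac{(i-1)(n-i)}{(k+1-i)(m-i)}.\]
Note that $w_1=0$ and $w_2=1$. Put
\[w=-w_0=\frac{(k-1)(2k-1)(3k+1)}{(k+1)(2k+1)(3k-1)}.\]

\begin{lemma}\label{second}
If $\cal F$ is left-compressed, then
\[\sum_{i=1}^kw_i\ip{\psi_i}{\psi_i+2t_ig_i}\le w\,a(1-2\alpha+a).\]
\end{lemma}

\begin{proof}
We pass to $(k+1)$-sets. With $Y=A\cup\{z\}$, define
\[\Psi(Y)=\E[f(B)f(C)\mid Y],\qquad\Phi(Y)=\E[g(B)g(C)\mid Y].\]
Let $x<y$, $y\in Y$ and $x\notin Y$. The transposition $\tau_{xy}$ maps the partitions $(B,C)$ of $[n]\setminus Y$ bijectively to those of $[n]\setminus\tau_{xy}Y$, replacing $x$ by $y$. This cannot increase $f(B)$ or $f(C)$. Hence $\Psi(\tau_{xy}Y)\le\Psi(Y)$ and $\Phi(\tau_{xy}Y)\ge\Phi(Y)$, and (\ref{dirichlet}) gives $\ip\Psi{L\Phi}\le0$. Also $\ip\Psi\Phi\ge0$, since both functions are nonnegative. As $i(n+1-i)-n=(i-1)(n-i)$, we obtain
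\begin{equation}\label{upstairs}
\sum_{i=0}^{k+1}(i-1)(n-i)\ip{\Psi_i}{\Phi_i}=\ip\Psi{L\Phi}-n\ip\Psi\Phi\le0.
\end{equation}

We have $\Phi(Y)-\Psi(Y)=\E[2g(B)-1\mid Y]$. So $\Phi-\Psi$ is the image of a function on $k$-sets under a linear map commuting with permutations, and has no component in $V_{k+1}$. Thus $\Psi_{k+1}=\Phi_{k+1}$. The term $i=k+1$ in (\ref{upstairs}) is therefore nonnegative and may be dropped.

For a function $u$ on $(k+1)$-sets, let $(Pu)(A)$ be the average of $u$ over the $m$ sets of size $k+1$ containing $A$. Then $\psi=P\Psi$ and $\varphi=P\Phi$, so $\psi_i=P\Psi_i$ and $\varphi_i=P\Phi_i$. The operator $P^*P$ averages over deleting a random element and then adding a random element outside the resulting $k$-set. Each neighbour in the Johnson graph is reached with probability $\frac1{(k+1)m}$, so $P^*P=I-\frac{L}{(k+1)m}$. Since $(k+1)+m=n+1$, it follows that
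\[\ip{\psi_i}{\varphi_i}=\frac{(k+1-i)(m-i)}{(k+1)m}\ip{\Psi_i}{\Phi_i}\qquad(0\le i\le k).\]
Substituting into (\ref{upstairs}) and multiplying by a positive constant gives $\sum_{i=0}^kw_i\ip{\psi_i}{\varphi_i}\le0$. By (\ref{phipsi}), this is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main1}}

We first verify the numerical facts needed to combine Lemmas \ref{identities}, \ref{first} and \ref{second}.

\subsection{Elementary inequalities}

Let $k\ge2$, and keep the notation $n,m,r,t_i,w_i,w$ of Section 3. Put
\[c=\frac{3k-1}m=2(r+t_2),\qquad b=\frac{2k(2k-1)}{m(3k-1)},\qquad\gamma_i=cr-b(r+t_i).\]
Clearing denominators shows that
\begin{equation}\label{sizes}
0<w<1,\qquad\tfrac13\le b<1\le c.
\end{equation}
For $1\le i\le k$ and vectors $u,v$ in a real inner product space, define
\[q_i(u,v)=w_i\ip u{u+2t_iv}-c\ip uv+\gamma_i\|v\|^2.\]

\begin{lemma}\label{forms}
We have $q_1(u,v)=c\,(r\|v\|^2-\ip uv)$ and $q_2(u,v)=\|u-rv\|^2$. For $3\le i\le k$, we have $q_i(u,v)>0$ unless $u=v=0$.
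\end{lemma}

\begin{proof}
The first formula holds because $w_1=0$ and $t_1=-r$. The second holds because $w_2=1$, $2t_2-c=-2r$ and
\[\gamma_2=c\left(r-\frac b2\right)=cr\cdot\frac k{3k-1}=r^2.\]
For $i\ge3$ it suffices, by the Cauchy--Schwarz inequality, to prove
\begin{equation}\label{disc}
(c-2w_it_i)^2<4w_i\gamma_i.
\end{equation}
For $2\le i\le k$ we have $\frac{k-1}{k+1-i}\ge1$ and $\frac{n-i}{m-i}=1+\frac k{m-i}\ge\frac{3k-1}{2k-1}$, so $w_i\ge i-1$. Also
\[\gamma_i=r^2+b(t_2-t_i)\ge r^2.\]
For $2\le i<k$,
\[\frac{w_{i+1}|t_{i+1}|}{w_i|t_i|}=\frac i{i-1}\cdot\frac{n-i-1}{n-i}\cdot\frac{k+1-i}{2k-i}\le2\cdot1\cdot\frac12=1.\]
Hence $w_i|t_i|\le t_2$ for $2\le i\le k$, and consequently
\begin{equation}\label{middle}
|c-2w_it_i|\le c+2t_2=\frac{4k-2}m<4r.
\end{equation}
We distinguish three cases.
\begin{itemize}
\item $i\ge5$. Then $4w_i\gamma_i\ge16r^2$, and (\ref{disc}) follows from (\ref{middle}).
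\item $i=4$. Since $t_4>0$, we have $0<c-2w_4t_4<c<3r$, while $4w_4\gamma_4\ge12r^2$.
\item $i=3$. Here $t_2-t_3=\frac{3(k-1)^2}{2m(2k-1)}$, so
\[m^2\gamma_3=k^2+\frac{3k(k-1)^2}{3k-1}>k^2+(k-1)^2.\]
Thus $4w_3\gamma_3m^2>8\big(k^2+(k-1)^2\big)>(4k-2)^2$, and (\ref{disc}) follows from (\ref{middle}).\qedhere
\end{itemize}
\end{proof}

The density of $\cal C(3k+1,k)$ is
\[\alpha_0=1-\binom{3k-1}k\Big/\binom{3k+1}k=1-\frac{2m}{3n}=\frac{5k+1}{3n}>\frac12.\]
For real $\alpha$ and $a$, let
\[R(\alpha,a)=wa(1-2\alpha+a)-ca\alpha+(c-b)r\alpha(1-\alpha)-b(a-\alpha^2).\]

\begin{lemma}\label{scalar}
If $\alpha\ge\alpha_0$ and $\alpha-\frac13\le a\le\frac13$, then $R(\alpha,a)\le0$. Equality holds only if $\alpha=\alpha_0$ and $a=\alpha_0-\frac13$.
\end{lemma}

\begin{proof}
In this region, (\ref{sizes}) gives
\[\frac{\partial R}{\partial a}=w(1-2\alpha+2a)-c\alpha-b\le\frac23-\frac12-\frac13<0.\]
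So it is enough to consider
\begin{align*}
R_0(\alpha):=R(\alpha,\alpha-\tfrac13)={}&w(\alpha-\tfrac13)(\tfrac23-\alpha)-c\alpha(\alpha-\tfrac13)\\
&+(c-b)r\alpha(1-\alpha)-b\big(\alpha(1-\alpha)-\tfrac13\big).
\end{align*}
For $\alpha\ge\frac12$, using (\ref{sizes}) again,
\[R_0'(\alpha)=\big(b-w-(c-b)r\big)(2\alpha-1)-c(2\alpha-\tfrac13)\le b(2\alpha-1)-c(2\alpha-\tfrac13)<0.\]
It remains to check that $R_0(\alpha_0)=0$. We have $\alpha_0-\frac13=\frac{2k}{3n}$, $\frac23-\alpha_0=\frac{k+1}{3n}$ and $2k(k+1)w=bn(k-1)$. Therefore
\begin{align*}
9n^2R_0(\alpha_0)&=bn(k-1)-2ck(5k+1)+2(c-b)k(5k+1)+b(7k^2+4k+1)\\
&=b\big((3k^2-2k-1)-(10k^2+2k)+(7k^2+4k+1)\big)=0.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

If $n=3k$, at most two parts of a random partition of $[n]$ into three $k$-sets lie in $\cal F$. This gives Kleitman's bound $|\cal F|\le\frac23\binom{3k}k=\binom{3k-1}k$. So it remains to prove the statement for $n\ge3k+1$.

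By Lemmas \ref{shift} and \ref{reverse}, it suffices to show that a left-compressed $\cal F$ with $\nu(\cal F)\le2$ satisfies $|\cal F|\le|\cal C(n,k)|$, with equality only if $\cal F=\cal C(n,k)$. This is obvious for $k=1$. For $k\ge2$ we use induction on $n$.

\medskip
{\bf Case I.} $n\ge3k+2$.

By Lemma \ref{link} and the induction hypothesis,
\[|\cal F|=|\cal F(\bar n)|+|\cal F(n)|\le|\cal C(n-1,k)|+|\cal C(n-1,k-1)|=|\cal C(n,k)|.\]
Equality forces $\cal F(\bar n)=\cal C(n-1,k)$ and $\cal F(n)=\cal C(n-1,k-1)$, that is, $\cal F=\cal C(n,k)$.

\medskip
{\bf Case II.} $n=3k+1$.

{\em Proof of the inequality.} We use the notation of Section 3 and assume that $\alpha\ge\alpha_0$. By Lemmas \ref{first} and \ref{forms}, each $q_i(\psi_i,g_i)$ is nonnegative. By Lemmas \ref{identities} and \ref{second},
\begin{align*}
0\le\sum_{i=1}^kq_i(\psi_i,g_i)={}&\sum_{i=1}^kw_i\ip{\psi_i}{\psi_i+2t_ig_i}-c\sum_{i=1}^k\ip{\psi_i}{g_i}\\
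&+(c-b)r\sum_{i=1}^k\|g_i\|^2-b\sum_{i=1}^kt_i\|g_i\|^2\ \le\ R(\alpha,a).
\end{align*}
Lemma \ref{identities} also gives $\alpha-\frac13\le a\le\frac13$. Hence Lemma \ref{scalar} shows that $R(\alpha,a)=0$, $\alpha=\alpha_0$ and $a=\alpha_0-\frac13$. In particular, $|\cal F|$ cannot exceed $|\cal C(n,k)|$.

{\em Proof of the uniqueness.} Suppose that $\alpha=\alpha_0$. By the above, every $q_i(\psi_i,g_i)$ is zero. Lemmas \ref{first} and \ref{forms} give $\psi_1=rg_1$, $\psi_2=rg_2$, and $\psi_i=g_i=0$ for $i\ge3$. Also $\psi_0=a=\frac{2k}{3n}=rg_0$. Thus
\[\psi=rg\qquad\text{and}\qquad g=g_0+g_1+g_2.\]
Let $\cal G=\binom{[n]}k\setminus\cal F$. Since $\ip g\varphi=1-3\alpha+3a=0$, the function $\varphi$ vanishes on $\cal G$. By (\ref{phipsi}), $Tg=\frac{1-r}2$ on $\cal G$. The identity
\[Tg-t_2g=(1-t_2)g_0-(r+t_2)g_1\]
now shows that $g_1$ is constant on $\cal G$.

Write $g_1=\sum_xp_x\chi_x$ with $\sum_xp_x=0$. For $x<y$ we have $p_y-p_x=\partial_{xy}g\ge0$. So $A_0=\{n-k+1,\dots,n\}$ maximizes $g_1$. Moreover $A_0\in\cal G$, since otherwise the left-compressed family $\cal F$ would contain every $k$-set. Hence every member of $\cal G$ maximizes $g_1$.

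If $p_n>p_{n-k+1}$, then every member of $\cal G$ contains $n$. This is impossible because $1-\alpha_0=\frac{4k+2}{3n}>\frac kn$. So the final segment $S=\{x:p_x=p_n\}$ contains $A_0$, and $\cal G\subseteq\binom Sk$. For $x<y$ in $S$, the number $\partial_{xy}g$ is zero and is an average of nonnegative terms, so $\cal G$ is invariant under $\tau_{xy}$. It follows that $\cal G=\binom Sk$. Finally $|\cal G|=\binom{n-2}k$ gives $S=\{3,\dots,n\}$, and $\cal F=\cal C(n,k)$.\qed

\section{Proofs of Theorems \ref{main2} and \ref{main3}}

Let $\cal F\subseteq\binom{[n]}k$ have indicator function $f$ and density $\alpha$. Every $k$-set has $k(n-k)$ neighbours in the Johnson graph, and for $F\in\cal F$ exactly $(Lf)(F)$ of them lie outside $\cal F$. Therefore
\begin{equation}\label{paths}
\sum_Ed(E)(d(E)-1)=2\zeta_{k-1}(\cal F)=\binom nk\big(k(n-k)\alpha-\ip f{Lf}\big),
\end{equation}
where $E$ runs over $\binom{[n]}{k-1}$. We need the following estimate for $n=3k+1$.

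\begin{lemma}\label{moment}
Let $k\ge2$ and $n=3k+1$. Among the families $\cal F\subseteq\binom{[n]}k$ with $\nu(\cal F)\le2$, the sum $\sum_E(d(E)-1)(d(E)-2)$ is maximized by $\cal C(n,k)$.
\end{lemma}

\begin{proof}
By (\ref{paths}) and $\sum_Ed(E)=k|\cal F|$, the sum equals
\[\binom nk\big(k(2k-1)\alpha-\ip f{Lf}\big)+2\binom n{k-1}.\]
Put $\sigma=\alpha(1-\alpha)$ and $W=\|f_1\|^2=\|g_1\|^2$. By Lemma \ref{identities},
\[\sigma-\tfrac13\le a-\alpha^2\le-rW+t_2(\sigma-W),\]
which rearranges to $(3k-1)W\le\frac{2m}3-(3k+3)\sigma$. The eigenvalue of $L$ is $n$ on $V_1$ and at least $6k$ on $V_i$ for $i\ge2$. Hence
\begin{equation}\label{iso}
\ip f{Lf}\ge6k\sigma-(3k-1)W\ge3n\alpha(1-\alpha)-\frac{2m}3.
\end{equation}
For $\cal C(n,k)$ both ends of (\ref{iso}) equal $2k(1-\alpha_0)$, since each $k$-set outside $\cal C(n,k)$ has $2k$ neighbours in it. So it suffices to show that $J(\alpha)\le J(\alpha_0)$, where $J(\alpha)=k(2k-1)\alpha-3n\alpha(1-\alpha)$. We have
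\[J(\alpha_0)-J(\alpha)=(\alpha_0-\alpha)(2k^2-5k-2+3n\alpha).\]
The first factor is nonnegative by Theorem \ref{main1}. The second is positive for $k\ge3$, and equals $|\cal F|-4$ for $k=2$. In the remaining case $k=2$ and $|\cal F|\le3$, all seven codegrees are at most $3$. The sum is then at most $14$, whereas it is $40$ for $\cal C(7,2)$.
\end{proof}

\medskip
\noindent{\bf Proofs of Theorems \ref{main2} and \ref{main3}.}
First let $n=3k$. By (\ref{paths}), the bound $\ip f{Lf}\ge n\alpha(1-\alpha)$ and $\alpha\le\frac23$,
\[\co_2(\cal F)\le\binom{3k}kk\alpha(2k-2+3\alpha)\le2k^2\binom{3k-1}k.\]
The first inequality here is a case of Bey's inequality \cite{Bey}. The family $\binom{[3k-1]}k$ has codegree squared sum $(2k)^2\binom{3k-1}{k-1}$, which equals the right-hand side.

Now let $n\ge3k+1$. Take $h(x)=x^p$ for Theorem \ref{main2} and $h(x)=x(x-1)/2$ for Theorem \ref{main3}, so that $N_h$ is $\co_p$ or $\zeta_{k-1}$. In both cases $h(0)\le h(1)<h(2)$, and $h'',h'''\ge0$ on $(0,\infty)$. By Theorem \ref{main1}, it suffices to prove that
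\begin{equation}\label{goal}
N_h(\cal F)\le N_h(\cal C(n,k)),\quad\text{with equality only if }|\cal F|=|\cal C(n,k)|.
\end{equation}
By Lemmas \ref{shift} and \ref{convex}, we may assume that $\cal F$ is left-compressed. For $k=1$ we have $N_h(\cal F)=h(|\cal F|)$, and (\ref{goal}) is clear. For $k\ge2$ we use induction on $n$.

\medskip
{\bf Case I.} $n\ge3k+2$.

By Lemma \ref{link}, the induction hypothesis and Theorem \ref{main1}, each of the three terms on the right of (\ref{rec}) is at most the corresponding term for $\cal C(n,k)$. Equality forces $|\cal F(\bar n)|=|\cal C(n-1,k)|$ and $|\cal F(n)|=|\cal C(n-1,k-1)|$. This gives (\ref{goal}).

\medskip
{\bf Case II.} $n=3k+1$.

We bound $h$ by a quadratic polynomial on the possible codegrees, a device also used in \cite{CLZ2}. Let $M=n-k+1$, and let
\[Q(x)=h(1)+(h(2)-h(1))(x-1)+\eta(x-1)(x-2)\]
be the polynomial that agrees with $h$ at $1$, $2$ and $M$. Convexity gives $\eta\ge0$. For every integer $x\in[0,M]$, the error formula for interpolation gives some $\xi\in(0,M)$ with
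\[h(x)-Q(x)=\frac{h'''(\xi)}6(x-1)(x-2)(x-M)\le0.\]
All codegrees of $\cal C(n,k)$ equal $2$ or $M$, so $N_Q(\cal C(n,k))=N_h(\cal C(n,k))$. By Lemma \ref{moment},
\[N_h(\cal F)\le N_Q(\cal F)\le N_h(\cal C(n,k))-k\big(h(2)-h(1)\big)\big(|\cal C(n,k)|-|\cal F|\big).\]
Together with Theorem \ref{main1}, this proves (\ref{goal}).\qed

\section{Concluding remarks}

We have proved Conjecture \ref{EMC} for $s=2$, together with its version in $\ell_2$-norm. The proof does not settle any case with $s\ge3$. The forms $q_i$ are positive definite for $i\ge3$, so the argument can be sharp only for a family whose indicator function lies in $V_0\oplus V_1\oplus V_2$. The family of all $k$-sets meeting a fixed $s$-set has a nonzero component in $V_3$ once $s,k\ge3$. An extension to $s=3$ along these lines would therefore need a further inequality that is sharp on this component.

We have also not determined the maximum of $\co_p$ for $1<p<2$, where the interpolation in Section 5 has the wrong sign. We expect $\cal C(n,k)$ to be extremal for all $n\ge3k+1$ in that range as well.

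\end{document}
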